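\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\DD}{\mathfrak D}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Am}{\operatorname{Am}}
\newcommand{\Ev}{\operatorname{Ev}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{say}[theorem]{}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\title[Stable conjugacy classes in the plane Cremona group]
{Stable conjugacy classes of large finite subgroups of the plane Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify finite subgroups of order greater than $648$ in the plane Cremona
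group up to stable conjugacy. One question is left open: whether a certain binary
dihedral subgroup of order $4n$, with $n$ odd, is stably linearizable.
\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $\Bbbk$ of characteristic $0$.
A finite subgroup $G\subset\Cr_2(\Bbbk)$ can be regularized on a smooth projective
rational surface $X$. Two subgroups $G$ and $G'$, regularized on $X$ and $Y$, are
\emph{stably conjugate} if, for some isomorphism $G\simeq G'$ and some $a$, there is an
equivariant birational map $X\times\PP^a\dashrightarrow Y\times\PP^a$, with trivial
action on $\PP^a$.

\begin{question}
When are two finite subgroups of $\Cr_2(\Bbbk)$ stably conjugate?
\end{question}

Ordinary conjugacy is studied by means of fixed curves and the Sarkisov program
\cite{BB,Bl,DI,CTZ}. Work on stable conjugacy has mostly compared a subgroup with a
linear one. Stably linearizable subgroups that are not linearizable were found in
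\cite{LPR,HT,TZ}. In the opposite direction, Bogomolov and Prokhorov \cite{BP} showed
that $H^1(G,\Pic(X))$ records the genus of the fixed curve of an element of prime order,
and Prokhorov \cite{P} determined the actions for which this obstruction can vanish.
Being a finite group, $H^1(G,\Pic(X))$ does not by itself separate the members of a
continuous family (cf.\ \cite[\S6]{P2}).

In this paper we compare arbitrary pairs of subgroups. To state the result, recall
that $X$ can be chosen to be a del Pezzo surface or a relatively $G$-minimal conic
bundle $X\to B=\PP^1$ \cite{I1}. In the second case let $G_F$ be the kernel of the
action on $B$, let $\Delta\subset B$ be the discriminant, and put
$m=|\Delta|=8-K_X^2$. An involution $\tau\in G_F$ fixes pointwise a bisection $C_\tau$.
We distinguish five series of subgroups. In the last four, $X$ is such a conic bundle
with $m\ge4$.
\begin{itemize}
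\item[(A)] $K_X^2\ge5$.
\item[(B)] $G_F=\langle\tau\rangle$ has order $2$, and $C_\tau$ is irreducible and rational.
\item[(C)] $G_F$ is cyclic and fixes two sections pointwise. The action of $G$ on this
pair of sections defines a character $\chi:G\to\{\pm1\}$.
\item[(E)] $m=4$, the group $G_F$ is dihedral of order $\ge4$, and a cyclic subgroup of
index $2$ in $G_F$ fixes two sections pointwise.
\item[(H)] Some $C_\tau$ has genus $\ge2$. We exclude the case where
$G_F\simeq(\ZZ/2\ZZ)^2$ and the three curves have genera $2,1,1$.
\end{itemize}
Every finite subgroup of order greater than $648$ belongs to one of these series
(Lemma \ref{648}). Series (B) consists of one conjugacy class for each odd $n\ge3$,
namely the binary dihedral group of order $4n$ acting on the surface $X_n$ of
\cite[Construction 8.4]{P}.

A \emph{Latt\`es map} $(B,\Delta)\to(B',\Delta')$ between lines with four marked points is
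a non-constant morphism that lifts to the double covers branched over $\Delta$ and $\Delta'$.
The Amitsur groups $\Am(X,H)\subset H^2(H,\Bbbk^*)$ are recalled in \ref{invariants}.

\begin{theorem}\label{main}
Let $G$ and $G'$ be subgroups from the five series, acting on $X$ and $Y$. Exclude the
case where one is in {\rm(A)} and the other in {\rm(B)}. If $G$ and $G'$ are stably
conjugate, then they are in the same series. Within each series the following holds.
\begin{enumerate}
\item In {\rm(A)}, they are stably conjugate if and only if, for some isomorphism
$G\simeq G'$, we have $\Am(X,H)=\Am(Y,H)$ for all $H\subset G$.
\item In {\rm(B)} and {\rm(H)}, they are stably conjugate if and only if they are conjugate.
\item In {\rm(C)}, they are stably conjugate if and only if the triples $(G,G_F,\chi)$ and
$(G',G'_F,\chi')$ are isomorphic. They are then conjugate in $\Cr_3(\Bbbk)$.
\item In {\rm(E)}, they are stably conjugate if and only if $G$ is conjugate to the
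subgroup obtained from $Y\to B'$ by base change along a $G'/G'_F$-equivariant Latt\`es map
of odd degree.
\end{enumerate}
\end{theorem}

In series (H) no assumption on the second subgroup is needed.

\begin{theorem}\label{rigid}
Any subgroup of $\Cr_2(\Bbbk)$ that is stably conjugate to a subgroup $G$ of series {\rm(H)}
is conjugate to $G$.
\end{theorem}

Series (C) behaves in the opposite way. It contains arbitrarily large sets of pairwise
non-conjugate subgroups that act on birationally rigid conic bundles and become
conjugate after adding one variable (Example \ref{example}).

Two things are not done here. First, we do not classify the subgroups outside the five
series, all of which have order at most $648$. Second, we do not settle the comparison
excluded in Theorem \ref{main}. Subgroups of a binary dihedral group have trivial Schur
multiplier, so by part (1) this comparison is exactly the question whether $X_n$ is
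stably linearizable. Tschinkel and Zhang \cite{TZ} proved that $X_3$ is. Their proof uses
rationality of universal torsors, which fails in general for conic bundles with $m\ge6$
\cite{STZ}. For $n\ge5$ the question remains open.

The proof is organized as follows. Series (A) is treated in \S\ref{sA} by classical
facts on surfaces over non-closed fields. In \S\ref{sCB} we describe the conic bundles
that occur. The main tool is in \S\ref{sFix}: restricting $H^1(\langle\tau\rangle,\Pic(X))$
to the fixed locus shows that a stable conjugacy induces morphisms between fixed curves.
In \S\ref{sH} and \S\ref{sE} we compare these morphisms for different involutions and
recover the action on the base. In series (C), treated in \S\ref{sC}, all fixed curves are
rational, and we use the set of components of the fixed locus instead.

\section{Preliminaries}

\begin{say}{\bf Notation.}
A \emph{$G$-surface} is a smooth projective rational surface with a faithful action of a
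finite group $G$. We write $\sim$ for equivariant birational equivalence, and call $X$ and
$Y$ \emph{stably birational} if $X\times\PP^a\sim Y\times\PP^a$ for some $a$. The dihedral
group of order $2n$, $n\ge2$, is $\DD_n$. The set of connected components of the fixed
locus $X^\tau$ is $\pi_0(X^\tau)$. When two surfaces $X$ and $Y$ are compared, the objects
attached to $Y$ carry a prime.
\end{say}

\begin{say}{\bf Twisting.}\label{twist}
Let $G$ act faithfully on a variety $Z$, and let $\mathcal E$ be a $G$-vector bundle of
rank $r$ on it. By the no-name lemma, $\mathcal E\sim Z\times\mathbb A^r$ and
$\PP(\mathcal E)\sim Z\times\PP^{r-1}$.

Fix a faithful representation $V$ and put $K=\Bbbk(V)^G$. For a quasi-projective
$G$-variety $Z$, let $Z_K=(Z\times\operatorname{Spec}\Bbbk(V))/G$ be its twist (see
\cite{DR}). If $X_K$ and $Y_K$ are stably birational over $K$, then
$X\times V\times\PP^a\sim Y\times V\times\PP^a$ for some $a$. By the no-name lemma, the
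$G$-surfaces $X$ and $Y$ are then stably birational.
\end{say}

\begin{say}{\bf Two invariants.}\label{invariants}
Let $\Phi:X\times\PP^a\dashrightarrow Y\times\PP^a$ be an equivariant birational map, and
let $Z$ be a smooth projective $G$-variety resolving it. The module $\Pic(Z)$ is the direct
sum of $\Pic(X)$ and a permutation module, and the same holds with $Y$ in place of $X$.
So for every $H\subset G$ we get an isomorphism
\[
\Phi^*:H^1(H,\Pic(Y))\simeq H^1(H,\Pic(Z))\simeq H^1(H,\Pic(X)).
\]
These isomorphisms commute with restriction to subgroups (see \cite{BP}).

The \emph{Amitsur group} $\Am(X,H)$ is the image of the map $\Pic(X)^H\to H^2(H,\Bbbk^*)$
that sends a class to the obstruction to its linearization. It is a birational invariant
\cite[\S6]{BCDP}. It does not change when $X$ is replaced by $X\times\PP^a$, so it is a
stable birational invariant.
\end{say}

\section{Surfaces with $K_X^2\ge5$}\label{sA}

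\begin{lemma}\label{point}
Let $S$ be a smooth projective geometrically rational surface with $K_S^2\ge5$ over a field
$L$ of characteristic $0$. Assume that, for every finite extension $L_1/L$, every
$\operatorname{Gal}(\bar L/L_1)$-invariant class in $\Pic(S_{\bar L})$ is represented by a
divisor over $L_1$. Then $S$ is $L$-rational.
\end{lemma}

\begin{proof}
It suffices to find a point \cite[\S4]{I2}. The hypothesis passes to finite extensions and
to minimal models. So we may assume that $S$ is a del Pezzo surface of degree $5$, $6$ or
$9$, or a form of a Hirzebruch surface $\mathbb F_e$ \cite{I1}.

A surface of degree $5$ always has a point. In degree $9$ the class of a line is defined
over $L$. A form of $\mathbb F_0$ is the Weil restriction of a conic over a quadratic
\'etale algebra, and a form of $\mathbb F_e$ with $e>0$ has a section over a conic. In both
cases the hypothesis, applied to the rulings, shows that the conic splits.

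In degree $6$ we can contract three lines over an extension of degree $1$ or $2$, and two
opposite lines over an extension of degree $1$ or $3$. By the previous cases, $S$ is
rational over both extensions. The complement of the six lines is a torsor under a torus.
Its class is killed by $2$ and by $3$, so it has a point.
\end{proof}

\begin{proposition}\label{propA}
Two $G$-surfaces $X$ and $Y$ with $K_X^2,K_Y^2\ge5$ are stably birational if and only if
$\Am(X,H)=\Am(Y,H)$ for all $H\subset G$.
\end{proposition}

\begin{proof}
Necessity is in \ref{invariants}. For the converse put $L=K(Y_K)=\Bbbk(V\times Y)^G$. The
Galois group of $L$ acts on the geometric Picard group of $X_K\otimes L$ through $G$.

Let $D\in\Pic(X)^H$, and choose $D'\in\Pic(Y)^H$ with the same obstruction. Then $D-D'$ is
$H$-linearizable on $X\times Y$. Hence $D$ is defined on the twist over
$\Bbbk(V\times Y)^H$. So Lemma \ref{point} applies to $X_K\otimes L$, and $X_K\times Y_K$ is
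birational to $Y_K\times\PP^2$. By symmetry it is birational to $X_K\times\PP^2$. We conclude
by \ref{twist}.
\end{proof}

\section{Conic bundles}\label{sCB}

Let $X\to B$ be a relatively $G$-minimal conic bundle, and put $G_B=G/G_F$. Let $F$ be the
class of a fiber and $X_\eta$ the generic fiber. For $b\in\Delta$, let $F_b^+$ and $F_b^-$ be
the components of the fiber over $b$, and let $R_b$ be its node. Relative minimality means
that each such pair of components is switched by some element of $G$. For $1\ne h\in G_F$,
let $C_h$ be the union of the curves fixed pointwise by $h$. The material of \ref{local} and
\ref{types} is standard (cf.\ \cite[\S5]{DI}, \cite[\S8]{P}).

\begin{lemma}\label{local}
\begin{enumerate}
\item If $g\in G$ switches the components of a fiber and has order $e$ on $B$, then $g$ has
order $2e$.
\item For $1\ne h\in G_F$, the curve $C_h$ is a smooth bisection without vertical
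components. It is branched exactly over those $b\in\Delta$ for which $h$ switches $F_b^\pm$,
and there it passes through $R_b$. For the other $b\in\Delta$ it meets both components, and
$R_b$ is an isolated fixed point. There are no other isolated fixed points.
\end{enumerate}
\end{lemma}

\begin{proof}
The stabilizer of $R_b$ acts faithfully on the tangent space at $R_b$. It multiplies the
Hessian $uv$ of $X\to B$ by its character on $T_bB$. An element that exchanges the two
axes and multiplies $uv$ by $\zeta$ has square $\zeta\cdot\mathrm{id}$. This proves (1).

An element $1\ne h\in G_F$ that preserves the axes has eigenvalues $\alpha^{\pm1}\ne1$ at
$R_b$. At a fixed point where the fiber is smooth, $h$ has eigenvalue $1$ transversally to
the fiber, hence a non-trivial eigenvalue along it. So such a point lies on a fixed curve
transversal to the fiber. A smooth fiber contains two such points. A degenerate fiber that
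is not switched contains one on each component. On a switched fiber the only fixed point
is the node. This proves (2).
\end{proof}

\begin{say}{\bf Four types.}\label{types}
Assume that $m\ge4$. By Lemma \ref{local}, the group $G_F$ has even order and embeds in the
orthogonal group of $uv$ at each node. Let $N\subset G_F$ consist of the elements that switch
no fiber. It is cyclic and normal in $G$.

If $N=\{1\}$, then $G_F$ embeds in $(\ZZ/2\ZZ)^\Delta$, and there are two possibilities.
\begin{itemize}
\item[I.] $G_F\simeq\ZZ/2\ZZ$, and its fixed curve is irreducible.
\item[II.] $G_F\simeq(\ZZ/2\ZZ)^2$, and the three fixed curves are irreducible.
\end{itemize}
If $N\ne\{1\}$, then $N$ fixes two disjoint sections $S^+$ and $S^-$. We label the components
so that $F_b^\pm$ meets $S^\pm$. The action on $\{S^+,S^-\}$ gives a character $\chi$. An
element $g$ fixing $b\in\Delta$ switches $F_b^\pm$ if and only if $\chi(g)=-1$. Again there
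are two possibilities.
\begin{itemize}
\item[III.] $G_F=N$. This is series (C).
\item[IV.] $G_F\simeq\DD_d$, where $d=|N|$. The elements of $G_F\setminus N$ are involutions,
which we call \emph{reflections}. Their fixed curves are branched over all of $\Delta$.
This is series (E) if $m=4$, and is contained in (H) otherwise.
\end{itemize}

When $G_F=\{1,\tau_1,\tau_2,\tau_3\}\simeq\DD_2$, in type II or IV, we write $C_i=C_{\tau_i}$.
Then $\Delta=\Delta_1\sqcup\Delta_2\sqcup\Delta_3$, where $\Delta_i$ consists of the fibers not
switched by $\tau_i$. The curve $C_i$ is branched over $\Delta\setminus\Delta_i$, so the
numbers $|\Delta_i|$ have the same parity. The fixed points of $G_F$ are the nodes, and a
node over $\Delta_i$ lies on $C_j$ exactly when $j\ne i$.
\end{say}

\begin{lemma}\label{648}
A finite subgroup of $\Cr_2(\Bbbk)$ outside the five series has order at most $648$.
\end{lemma}

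\begin{proof}
A del Pezzo surface of degree $\le4$ has at most $648$ automorphisms \cite[\S6]{DI}. The
conic bundles outside the series are those of type I with a fixed curve of genus $1$, and
those of type II for which the sizes of the $\Delta_i$ are $(0,2,2)$, $(1,1,3)$, $(2,2,2)$ or
$(1,3,3)$. In these cases $G_B$ preserves a set of between $4$ and $7$ points, so
$|G_B|\le24$ and $|G|\le96$.
\end{proof}

In the next two lemmas, $X$ and $Y$ are conic bundles over the same $G$-curve $B$.

\begin{lemma}\label{tsen}
Let $\varphi$ be a $G$-equivariant isomorphism over $\Bbbk(B)$ between invariant reduced
subschemes of degree $2$ of $X_\eta$ and $Y_\eta$. Assume that all isomorphisms of the
geometric generic fibers that extend $\varphi$ commute with $G_F$. Then $X\sim Y$.
\end{lemma}

\begin{proof}
These isomorphisms form a curve over $\Bbbk(B)$ that is geometrically isomorphic to $\Gm$.
The group $G_B$ acts on it semilinearly, so it descends to an open subset of a smooth conic
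over $\Bbbk(B)^{G_B}$. By Tsen's theorem it has a rational point. Such a point is a
$G$-equivariant isomorphism $X_\eta\to Y_\eta$.
\end{proof}

\begin{lemma}\label{centralizer}
If $G_F$ is dihedral and there is a $G_F$-equivariant isomorphism $\theta:X_\eta\to Y_\eta$
over $\Bbbk(B)$, then $X$ and $Y$ define conjugate subgroups of $\Cr_2(\Bbbk)$.
\end{lemma}

\begin{proof}
For $g\in G$, the transformations $\theta g\theta^{-1}$ and $g$ of $Y$ act in the same way on
$B$ and on $G_F$. So they differ by an element of the centralizer of $G_F$ in
$PGL_2(\Bbbk(B))$. This centralizer is contained in $G_F$.
\end{proof}

\begin{say}{\bf Series (B).}\label{seriesB}
We recall why this series is as stated in the introduction (see \cite[Theorem 8.3]{P}).
Write $C_\tau\to B$ as $c\mapsto c^2$. The group $G_B$ acts by maps $c\mapsto\alpha c^{\pm1}$.
It is faithful on $B$, so its subgroup of rotations has odd order $n$. A fiber over
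$b\ne0,\infty$ is degenerate only if some element exchanges the two points of $C_\tau$ over
$b$. Such points $b$ form at most one orbit, of length $n$. Hence $m=n+2$ and
$G_B\simeq\DD_n$. By Lemma \ref{local}(1), $G\simeq\ZZ/n\ZZ\rtimes\ZZ/4\ZZ$. The equivariant
covering $C_\tau\to B$ is unique up to automorphisms of $G$. By Lemma \ref{tsen}, $n$
determines the conjugacy class.
\end{say}

\begin{say}{\bf Changing the character of $N$.}\label{power}
Let $X$ be of type III or IV. Choose a coordinate $w$ on $X_\eta$ with divisor $S^+-S^-$. Then
\[
g^*w=c_g\,w^{\chi(g)},\qquad c_g\in\Bbbk(B)^*.
\]
On $N$ the map $g\mapsto c_g$ is a faithful character $\lambda$. Every faithful character of
$N$ has the form $\lambda^j$ with $j$ prime to $2|N|$. For such $j$, the group $G$ acts
faithfully on $\Bbbk(B)(w^j)$. Let $X^{[j]}$ be a conic bundle with this function field.
\end{say}

\begin{lemma}\label{onevar}
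We have $X\times\PP^1\sim X^{[j]}\times\PP^1$.
\end{lemma}

\begin{proof}
The space $\Bbbk(B)w\oplus\Bbbk(B)w^{-1}$ is $G$-invariant. It defines a $G$-vector bundle
$\mathcal E$ on an open subset of $B$, and $\PP(\mathcal E)$ has a coordinate $z$ with
$g^*z=c_g^2z^{\chi(g)}$. On $X\times_B\PP(\mathcal E)$, the function $\tilde w=wz^{(j-1)/2}$
transforms in the same way as $w^j$. Since $\Bbbk(B)(w,z)=\Bbbk(B)(\tilde w,z)$, we get
\[
X\times_B\PP(\mathcal E)\sim X^{[j]}\times_B\PP(\mathcal E).
\]
Now apply the no-name lemma to both sides.
\end{proof}

\begin{lemma}\label{IV}
Two conic bundles of type {\rm IV} over the same $G$-curve, with the same $N$ and $\Delta$,
define conjugate subgroups.
\end{lemma}

\begin{proof}
Fix a reflection $s$ and write $s^*w=P/w$. The function $P$ is determined by $\Delta$ up to
squares, so after rescaling we may use the same $P$ on both surfaces. Put $y=w^2/P$. The
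fixed curves of the reflections are given by $y=\varepsilon$, where $\varepsilon^d=1$. Since
$G$ permutes them,
\begin{equation}\label{eps}
g^*y=\varepsilon_g\,y^{\chi(g)},\qquad\varepsilon_g^d=1.
\end{equation}

Choose $j$ with $\lambda'=\lambda^j$. In the coordinate $\tilde w=w^j/P^{(j-1)/2}$, the action on
$X^{[j]}$ is $g^*\tilde w=\varepsilon_g^{(j-1)/2}c_g\tilde w^{\chi(g)}$. If we identify $\tilde w$
with $w$, each of these transformations lies in $GN=G$. The action is faithful, so $X^{[j]}$
and $X$ define conjugate subgroups. Since $\varepsilon_s=1$, the group $G_F$ acts on $X^{[j]}$
and on the second surface by the same formulas. We conclude by Lemma \ref{centralizer}.
\end{proof}

\section{Fixed loci of involutions}\label{sFix}

\begin{say}{\bf Setup.}\label{setup}
Let $X$ and $Y$ be $G$-surfaces, and let $\Phi:X\times\PP^a\dashrightarrow Y\times\PP^a$ be an
equivariant birational map. Restrict $\Phi$ to a general slice $X\times\{p\}$ and project to
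$Y$. We get an equivariant rational map $\psi:X\dashrightarrow Y$, which need not be dominant.

Let an involution $\tau$ act on a smooth projective variety $Z$, and let $C$ be a component
of $Z^\tau$. Restriction of line bundles to $C$ defines a homomorphism
\[
r_C:\ H^1(\langle\tau\rangle,\Pic(Z))=\ker(1+\tau^*)/\operatorname{im}(1-\tau^*)
\longrightarrow\Pic(C)[2].
\]
It commutes with pull-back along equivariant morphisms. The relation between $H^1$ and fixed
curves goes back to \cite{BP} (see also \cite{KT}). What we use is its functoriality.
\end{say}

\begin{proposition}\label{curves}
Assume that $X$ is a conic bundle and that $\tau\in G_F$ is an involution such that $C=C_\tau$
is irreducible of genus $g>0$. Then $\psi$ induces a surjective morphism $\varphi_\tau:C\to C'$
onto a curve $C'\subset Y^\tau$ of genus $g$, and
\begin{equation}\label{compat}
\varphi_\tau^*\circ r_{C'}=r_C\circ\Phi^*.
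\end{equation}
This morphism is an isomorphism if $g\ge2$, and has odd degree if $g=1$.
\end{proposition}

\begin{proof}
For branch points $b$ and $c$ of $C\to B$, the class $F_b^+-F_c^+$ lies in $\ker(1+\tau^*)$ and
restricts to $R_b-R_c$. Such differences generate $\Pic(C)[2]$, so $r_C$ is surjective.

Let $Z$ be as in \ref{invariants}, and let $D\subset Z$ be the strict transform of the divisor
$C\times\PP^a$. It is a component of $Z^\tau$, hence smooth. It is birational to
$C\times\PP^a$, so $\Pic(D)[2]=\Pic(C)[2]$. Therefore $r_D$ is surjective.

The morphism $D\to Y$ takes values in a component $C'$ of $Y^\tau$. As
$H^1(\langle\tau\rangle,\Pic(Z))$ is pulled back from $Y$, the map $\Pic(C')[2]\to\Pic(D)[2]$ is
surjective. So $C'$ is a curve of genus at least $g$, and $D\to C'$ is non-constant. The
general fiber of $D\to C$ is rational, so $D\to C'$ factors through a morphism
$\varphi_\tau:C\to C'$. It satisfies \eqref{compat}, and it is the restriction of $\psi$ because
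$p$ is general.

By the Hurwitz formula, $C'$ has genus $g$, and $\deg\varphi_\tau=1$ if $g\ge2$. If $g=1$, then
the isogeny $\varphi_\tau^*$ is bijective on $2$-torsion, so its degree is odd.
\end{proof}

Since $\psi$ is equivariant, we have $\varphi_{h\tau h^{-1}}=h\varphi_\tau h^{-1}$ for all $h\in G$.

\begin{say}
Let $\Ev(\Delta)$ be the group of subsets of $\Delta$ of even cardinality, modulo taking
complements. In type IV we identify it with $\Pic(C_s)[2]$, for every reflection $s$, by
sending $\{b,c\}$ to $R_b-R_c$.
\end{say}

\begin{lemma}\label{indep}
Assume that $X$ and $Y$ are of type {\rm IV}, with $G_F=G'_F$ and $N=N'$. Then
$\varphi_s^*:\Ev(\Delta')\to\Ev(\Delta)$ does not depend on the reflection $s$. In particular,
it is $G$-equivariant.
\end{lemma}

\begin{proof}
For $b,c\in\Delta'$, let $\xi$ be the cocycle of $G_F$ with values in $\Pic(Y)$ that is $0$ on
$N$ and $F_b^+-F_c^+$ on all reflections. Let $\omega$ be a cocycle representing $\Phi^*\xi$.
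The group $N$ acts trivially on the lattice $\Pic(X)$. Hence $\omega$ vanishes on $N$ and takes
one value $M$ on all reflections.

From $M+s^*M=0$ we get $M\cdot F=0$, so $M=nF+\sum_{e\in\Delta}n_eF_e^+$. By \eqref{compat},
$\varphi_s^*\{b,c\}=\{e\mid n_e\text{ is odd}\}$. This does not depend on $s$.
\end{proof}

\begin{lemma}\label{nodes}
Assume that $X$ and $Y$ are conic bundles as in \ref{types} with $G_F=G'_F\simeq\DD_2$. Let
$\{i,j,l\}=\{1,2,3\}$ and $b\in\Delta_l$, and assume that $C_i$ and $C_j$ have positive genus.
Write $\varphi_i=\varphi_{\tau_i}$. Then one of the following holds:
\begin{enumerate}
\item $\varphi_i(R_b)=\varphi_j(R_b)$, and this point is a node over $\Delta'_l$;
\item $|\Delta'_i|=|\Delta'_j|=1$, and $\varphi_i(R_b)$ is the node over $\Delta'_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both images are fixed by $G_F$, so they are nodes. If they coincide, we have (1). Assume
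that they are distinct.

The curves $C_i$ and $C_j$ meet transversally at $R_b$. Resolve $\psi$ by equivariant blowups.
By induction on the number of blowups, the strict transforms of $C_i$ and $C_j$ are joined
over $R_b$ by a chain of $G_F$-invariant rational curves meeting at $G_F$-fixed points. The
group $\DD_2$ cannot act faithfully on $\PP^1$ with a fixed point, so each curve of the chain
is fixed pointwise by an involution in $G_F$.

The image of the chain is therefore a union of rational curves in $C'_1\cup C'_2\cup C'_3$.
Since $C'_i$ and $C'_j$ have positive genus, the image lies in $C'_l$. So $\varphi_i(R_b)$ lies
over $\Delta'_j$, and $\varphi_j(R_b)$ lies over $\Delta'_i$. The curve $C'_l$ is branched over
$\Delta'_i\cup\Delta'_j$ and has a rational component, so both sets have one element.
\end{proof}

\begin{lemma}\label{components}
For a central involution $\tau\in G$ there are $G$-equivariant maps
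$\pi_0(X^\tau)\to\pi_0(Y^\tau)$ and $\pi_0(Y^\tau)\to\pi_0(X^\tau)$.
\end{lemma}

\begin{proof}
Blow up the isolated fixed points of $\tau$ on $X$. The exceptional curves are fixed
pointwise, so the $G$-set $\pi_0(X^\tau)$ is unchanged and now consists of curves. The map
$\psi$ is defined at their generic points and sends each of them into a component of $Y^\tau$.
For the second map use $\Phi^{-1}$.
\end{proof}

\begin{lemma}\label{small}
Let $\tau$ be an involution of a smooth projective rational surface $S$.
\begin{enumerate}
\item If $S$ is a del Pezzo surface, then $\tau$ fixes no hyperelliptic curve of genus $\ge2$.
\item We have $|\pi_0(S^\tau)|\le4$ if $S$ is a del Pezzo surface, a Hirzebruch surface, or an
equivariant conic bundle on whose base $\tau$ acts non-trivially.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\tau$ acts non-trivially on $|-K_S|$, then a fixed curve $C$ is contained in a member
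of $|-K_S|$. So its genus $h^0(K_S+C)$ is at most $1$. Otherwise $\tau$ is a Geiser or Bertini
involution, and its fixed curve is not hyperelliptic \cite{BB}.

(2) Let $i$ be the number of isolated fixed points and $R$ the sum of the fixed curves. The
holomorphic Lefschetz formula gives $i-K_S\cdot R=4$. This settles the del Pezzo case.

If $\tau$ acts non-trivially on the base of a conic bundle, then $S^\tau$ lies in two fibers.
At a node of such a fiber the Hessian $uv$ changes sign, so $\tau$ fixes one branch pointwise
and acts by $-1$ on the other. Thus each of the two fibers contains at most two components
of $S^\tau$. Finally, a fiberwise involution of $\mathbb F_e$ fixes exactly two sections.
\end{proof}

\section{Fixed curves of genus at least $2$}\label{sH}

In this section we prove Theorem \ref{rigid}. Let $X$ be in series (H), and let $Y$ be a
minimal $G$-surface stably birational to $X$.

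\begin{say}
By Proposition \ref{curves}, some involution fixes a hyperelliptic curve of genus $\ge2$ on $Y$.
By Lemma \ref{small}(1), $Y$ is a conic bundle. A fixed curve of positive genus is horizontal,
so this involution lies in $G'_F$ and $m'\ge6$.

On a conic bundle with a fixed curve of genus $\ge2$, the group $G_F$ is generated by the
involutions in $G$ that fix curves of positive genus. This is clear in types I and IV. In
type II, at least two of the $C_i$ have positive genus unless the sizes of the $\Delta_i$ are
$(0,2,2)$. Applying Proposition \ref{curves} in both directions, we get $G_F=G'_F$.

Suppose that $C_\tau$ has genus $\ge2$. The hyperelliptic pencil is unique, so $\varphi_\tau$
induces an isomorphism $f_\tau:B\to B'$ that matches the branch points. If all the $f_\tau$
coincide, then their common value is $G$-equivariant.
\end{say}

\begin{say}{\bf Case $G_F\simeq\ZZ/2\ZZ$.}
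Here $\tau$ is central, so $\varphi_\tau$ and $f_\tau$ are $G$-equivariant. An involution of
$\PP^1$ is determined by its fixed points. Hence Lemma \ref{tsen} applies to $\varphi_\tau$ and
gives $X\sim Y$.
\end{say}

\begin{say}{\bf Case $G_F\simeq\DD_d$, $d\ge3$.}
Both surfaces are of type IV, and $N=N'$. Since $m\ge6$, a bijection $\Delta\to\Delta'$ is
determined by the isomorphism $\Ev(\Delta')\to\Ev(\Delta)$ that it induces. By Lemma \ref{indep},
the maps $f_s$ agree on $\Delta$, so they coincide. We conclude by Lemma \ref{IV}.
\end{say}

\begin{say}{\bf Case $G_F\simeq\DD_2$.}
Assume that $|\Delta_1|\le|\Delta_2|\le|\Delta_3|$, and write $f_i=f_{\tau_i}$. Then $g(C_1)\ge2$
and $g(C_2)\ge1$. We claim that all the $f_i$ that are defined coincide with $f=f_1$, and that
$f(\Delta_i)=\Delta'_i$ for every $i$.

Suppose first that $g(C_2)\ge2$, so that $|\Delta_3|\ge3$. Apply Lemma \ref{nodes} with
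$(i,j,l)=(1,2,3)$. Since $\varphi_1$ is injective, alternative (2) holds for at most one
$b\in\Delta_3$. If it does hold, then $C'_3$ is rational. So $C_3$ does not have positive genus,
which gives $|\Delta_1|\le1$ and $|\Delta_3|\ge5$. In either case $f_1$ and $f_2$ agree at three
points, so $f_1=f_2$. This map matches the branch points of both $C_1$ and $C_2$, hence it
matches each $\Delta_i$. If also $g(C_3)\ge2$, then no $C'_l$ is rational, and alternative (2)
never occurs. Then $f_3$ agrees with $f$ on $\Delta_1\cup\Delta_2$, so $f_3=f$.

Suppose now that $g(C_2)=1$. The sizes $(1,3,3)$ are excluded from (H), so $\Delta_1=\emptyset$
and $|\Delta_3|=4$. On $Y$ we have
\[
|\Delta'_1|+|\Delta'_3|=4<|\Delta'_2|+|\Delta'_3|.
\]
So $|\Delta'_1|\ne|\Delta'_2|$, and alternative (2) does not occur for $b\in\Delta_3$. Hence
$f(\Delta_3)\subset\Delta'_3$. It follows that $f(\Delta_3)=\Delta'_3$ and $\Delta'_1=\emptyset$.
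As $f_1$ is the only map defined in this case, the claim is proved.

Identify the $G$-curves $B$ and $B'$ by $f$. There are exactly four $G_F$-equivariant
isomorphisms between the geometric generic fibers of $X$ and $Y$, and $G_F$ permutes them
simply transitively. By restriction they correspond bijectively to the pairs consisting of a
bijection between the fixed points of $\tau_1$ and a bijection between the fixed points of
$\tau_2$. The double covers $C_i$ and $C'_i$ of $B$ have the same branch points, so they are
isomorphic over $B$. Hence one of these pairs is Galois invariant, and the corresponding
isomorphism is defined over $\Bbbk(B)$. Lemma \ref{centralizer} finishes the proof of
Theorem \ref{rigid}. \qed
\end{say}

\section{Conic bundles with two fixed sections}\label{sC}

\begin{say}\label{stab}
Let $X$ be in series (C), and let $\tau$ be the involution in $G_F$. It is central in $G$, and
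\[
\pi_0(X^\tau)=\{S^+,S^-\}\sqcup\{R_b\mid b\in\Delta\}.
\]
The stabilizers of the elements of this set are $G^+=\ker\chi$ and the stabilizers $G_b$ of the
points $b\in\Delta$. The character $\chi$ factors through $G_B$ and is non-trivial on each cyclic
group $G_b/G_F$. Since $m\ge4$, the group $G_B$ is not cyclic. So it is $\DD_n$ or $\Sym_4$
(cf.\ \cite[Theorem 8.6]{P}).

Distinct stabilizers of points in $G_B$ intersect trivially. Moreover, $G_b\not\subset G^+$, and
$G^+\not\subset G_b$ because $G_b\ne G$. Hence none of the groups $G^+$, $G_b$ is properly
contained in another one, and their intersection is $G_F$. Finally, an element $g\in G$ acts on
$G_F$ by $h\mapsto h^{\chi(g)}$, as one sees from \ref{power}.
\end{say}

\begin{proposition}\label{Cnec}
Let $Y$ be a $G$-surface of series {\rm(A)}, {\rm(B)} or {\rm(C)} that is stably birational to $X$.
Then $Y$ is in {\rm(C)}, and $(G,G_F,\chi)\simeq(G,G'_F,\chi')$.
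\end{proposition}

\begin{proof}
An equivariant map can only enlarge stabilizers. By \ref{stab}, the composition of the two maps
in Lemma \ref{components} preserves the stabilizers on $\pi_0(X^\tau)$. Hence the first map
preserves them too. So $\pi_0(Y^\tau)$ contains an orbit $G/H$ for each conjugacy class of
subgroups $H$ among $G^+$ and the $G_b$.

If $G_B\not\simeq\DD_2$, then $\Delta$ contains an orbit of length $\ge3$. If $G_B\simeq\DD_2$, then
it contains two orbits of length $2$ with distinct normal stabilizers. Together with $G/G^+$
this gives $|\pi_0(Y^\tau)|\ge5$.

A minimal surface of series (A) is a del Pezzo or Hirzebruch surface \cite{I1}. So
Lemma \ref{small}(2) excludes (A) and shows that $\tau\in G'_F$. In series (B) the set
$\pi_0(Y^\tau)$ has the $G$-fixed element $C'_\tau$, whereas $\pi_0(X^\tau)$ has none. This
excludes (B).

Thus $Y$ is in (C), with the same $\tau$. By symmetry the two families of stabilizers coincide,
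and so $G_F=G'_F$. If $|G_F|>2$, then the action of $G$ on $G_F$ shows that $\chi=\chi'$.

Let $|G_F|=2$ and $\chi\ne\chi'$. Then $\ker\chi$ is the stabilizer of a node of $Y$, and
$\ker\chi'$ is the stabilizer of a node of $X$. Such stabilizers are cyclic by
Lemma \ref{local}(1). So $G_B$ has two cyclic subgroups of index $2$, and $G_B\simeq\DD_2$. The
three subgroups of order $4$ containing $\tau$ are $\ker\chi$ and two stabilizers of nodes of
$X$. All three are cyclic, so $G$ is the quaternion group. One of its automorphisms takes $\chi$
to $\chi'$.
\end{proof}

\begin{proposition}\label{Csuf}
Two subgroups of series {\rm(C)} with isomorphic triples $(G,G_F,\chi)$ are conjugate in
$\Cr_3(\Bbbk)$.
\end{proposition}

\begin{proof}
Identify the triples. We first show that $B$ and $B'$ become isomorphic $G$-curves after an
automorphism of the triple. The groups $\DD_2$ and $\Sym_4$ have only one faithful action on
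$\PP^1$ up to isomorphism. Let $G_B\simeq\DD_n$ with $n\ge3$, and let $r$ generate its subgroup
of rotations. A faithful action is determined by the angle of $r$ up to sign. So it suffices to
find, for each $j\equiv1\bmod4$ prime to $|G|$, an automorphism of the triple that induces
$r\mapsto r^j$.

Assume that $\chi(r)=1$. Then the preimage $A\subset G$ of $\langle r\rangle$ is abelian. An element
$g$ that switches a fiber lies outside $A$, and $g^2=\tau$ by Lemma \ref{local}(1). The required
automorphism fixes $g$ and raises the elements of $A$ to the $j$-th power.

Assume that $\chi(r)=-1$, so that $n$ is even. Choose $s,t\in G$ whose images lie in
$\DD_n\setminus\langle r\rangle$ and such that $\rho=st$ maps to $r$. Put $\epsilon=\rho^n\in G_F$.
Since $\rho$ inverts $G_F$ and commutes with $\epsilon$, we have $\epsilon^2=1$. The group $G$ is the
quotient of the amalgam $\langle G_F,s\rangle*_{G_F}\langle G_F,t\rangle$ by the relation
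$(st)^n=\epsilon$.

Put $i=(j-1)/2$. It is even, so $\rho^i$ centralizes $G_F$. Hence there is a homomorphism $\theta$
from the amalgam to $G$ that is the identity on the first factor and $x\mapsto\rho^{-i}x\rho^i$ on
the second. We have $\theta(st)=\rho^jh$ with $h\in G_F$. Since $\rho^j$ inverts $G_F$, we get
$(\rho^jh)^2=\rho^{2j}$, and so $\theta(st)^n=\epsilon^j=\epsilon$. Thus $\theta$ descends to $G$. It is
the identity on $G_F$, is bijective on $G_B$, and preserves $\chi$, as required.

We may now assume that $B=B'$. Choose $j$ as in \ref{power} with $\lambda'=\lambda^j$.
Lemma \ref{tsen}, applied to the pairs of sections, gives $X^{[j]}\sim Y$. By Lemma \ref{onevar},
$X\times\PP^1\sim Y\times\PP^1$.
\end{proof}

\begin{example}\label{example}
Let $n\ge4$ be even, let $\zeta$ be a primitive root of unity of order $n^2$, and let $l$ be prime
to $n$. The transformations
\[
a_l:(x,w)\mapsto(\zeta^nx,\ \zeta^lw),\qquad
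s:(x,w)\mapsto\Bigl(\frac1x,\ \frac{x^n-x^{-n}}{w}\Bigr)
\]
generate a binary dihedral group $G_l$ of order $2n^2$, with $G_F=\langle a_l^n\rangle$.

Each element $a_l^is$ exchanges the sections $w=0$ and $w=\infty$, and its square is the involution
in $G_F$. If it preserved a smooth fiber, its square would fix that fiber pointwise, contrary to
Lemma \ref{local}(2). So a relatively minimal model has degenerate fibers exactly over
$x^{2n}=1$, and $K_X^2=8-2n\le0$. By Proposition \ref{Csuf}, all the groups $G_l$ are conjugate in
$\Cr_3(\Bbbk)$.

Since $K_X^2\le0$, a map conjugating $G_l$ to $G_{l'}$ in $\Cr_2(\Bbbk)$ preserves the fibration
(\cite{I2}, \cite[\S7]{DI}). It sends $a_l$ to some $a_{l'}^j$. The action on the base gives
$j\equiv\pm1\bmod n$, and the action of $G_F$ on the fibers gives $l\equiv\pm jl'\bmod n$. Thus
distinct classes $l\in(\ZZ/n\ZZ)^*/\{\pm1\}$ give non-conjugate subgroups of $\Cr_2(\Bbbk)$.
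\end{example}

\section{Conic bundles with four degenerate fibers}\label{sE}

\begin{say}\label{lattes}
Let $f:(B,\Delta)\to(B',\Delta')$ be a Latt\`es map of odd degree. With origins at suitable
ramification points, it lifts to an isogeny of odd degree. So it induces a bijection
$\Delta\to\Delta'$, and
\[
f^*(f(b))=b+2Q_b,\qquad b\in\Delta,
\]
for effective divisors $Q_b$. Hence, if $Y\to B'$ is in series (E) and $f$ is $G/G'_F$-equivariant,
then a relatively minimal model of $Y\times_{B'}B$ is in (E) and has discriminant $\Delta$.
\end{say}

\begin{proposition}\label{Enec}
Let $X$ and $Y$ be stably birational $G$-surfaces of series {\rm(E)}. Then there is an equivariant
Latt\`es map $f:(B,\Delta)\to(B',\Delta')$ of odd degree, and $X$ and $Y\times_{B'}B$ define conjugate
subgroups.
\end{proposition}

\begin{proof}
The reflections are exactly the involutions that fix an elliptic curve. So $G_F=G'_F$ and $N=N'$
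by Proposition \ref{curves}. By Lemma \ref{IV} it suffices to construct $f$.

Fix a reflection $s$, and let $u=(\varphi_s)_*:J\to J'$ be the induced isogeny of Jacobians. It has
odd degree, so on $2$-torsion it is the inverse of $\varphi_s^*$. By Lemma \ref{indep}, the map
$u:\Ev(\Delta)\to\Ev(\Delta')$ is $G$-equivariant.

The set $\Delta$ is a torsor under $J[2]=\Ev(\Delta)$, and $G_B$ acts on it faithfully. Let
$T\subset G_B$ be the kernel of the action on $\Ev(\Delta)$. It is also the kernel of the action on
$\Ev(\Delta')$. An element $\sigma\in T$ acts on $\Delta$ and $\Delta'$ by translations $t(\sigma)$ and
$t'(\sigma)$. We claim that
\begin{equation}\label{transl}
u(t(\sigma))=t'(\sigma).
\end{equation}

Let $\sigma\ne1$, and let $H\subset G$ be the preimage of $\langle\sigma\rangle$. For $b\in\Delta'$, the
class $M=F_b^++F_{\sigma b}^+-F$ on $Y$ satisfies $h^*M=\chi'(h)M$ for all $h\in H$. So
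$\xi(h)=\frac12(1-\chi'(h))M$ is a cocycle of $H$, and $\xi(s)$ restricts on $C'_s$ to
$\{b,\sigma b\}=t'(\sigma)$.

Let $\omega$ represent $\Phi^*\xi$. The map $h\mapsto\omega(h)\cdot F$ is a homomorphism $H\to\ZZ$, so
the values of $\omega$ are combinations of $F$ and the $F_e^+$, $e\in\Delta$. Reducing modulo $F$ and
modulo $2$, we get a cocycle $\bar\omega$ with values in the permutation module $(\ZZ/2\ZZ)^\Delta$.
The group $G_F$ acts trivially on this module, so $h\bar\omega(s)=\bar\omega(hsh^{-1})$ for $h\in H$.
As in Lemma \ref{indep}, $\omega$ is constant on reflections. Hence $\bar\omega(s)$ is a
$\sigma$-invariant subset of $\Delta$. By \eqref{compat} it represents the non-zero element
$\varphi_s^*t'(\sigma)$. So it is an orbit of $\sigma$, and this proves \eqref{transl}.

Choose origins $o\in\Delta$ and $o'\in\Delta'$. They identify $C_s$ with $J$ and $C'_s$ with $J'$, and
then $u$ descends to a Latt\`es map $f$. By \eqref{transl} it commutes with $T$. If $G_B=T$, we are
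done. Two cases remain.

Suppose that $G_B$ is generated by $T$ and an element $\gamma$ of order $3$. The reflections form at
most two conjugacy classes in $G_F$, so the image of the centralizer of $s$ has index at most $2$
in $G_B$. Hence $\gamma$ lifts to an element $\tilde\gamma$ commuting with $s$. This element commutes
with $\varphi_s$, and so with $u$. Take $o$ and $o'$ to be the points fixed by $\gamma$. Then the
identifications of the curves with their Jacobians commute with $\tilde\gamma$, and $f$ commutes
with $\gamma$.

Suppose that $G_B$ contains an odd permutation of $\Delta$. The sign of a permutation is determined
by its action on $\Ev(\Delta)$, so the sign characters of $\Delta$ and $\Delta'$ coincide. Both
quadruples are therefore harmonic, and $G_B$ is $\ZZ/2\ZZ$, $\DD_2$, $\ZZ/4\ZZ$ or $\DD_4$. For each
of these groups, a faithful action on four points with non-trivial sign character is determined
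by that character. So there is an equivariant bijection $\Delta\to\Delta'$. An odd permutation
preserves only one partition into two pairs, and here this is the harmonic one. Hence the
bijection matches the harmonic partitions and extends to an isomorphism $B\to B'$. This is an
equivariant Latt\`es map of degree $1$.
\end{proof}

For the converse we join $X$ and $Y$ by a variety whose fibers over both are intersections of two
quadrics. These are the descent varieties of Ch\^atelet surfaces, whose rationality is due to
Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS}. Their use in stable rationality goes
back to \cite{BCSS}.

\begin{proposition}\label{Esuf}
In the situation of \ref{lattes}, the $G$-surfaces $X\sim Y\times_{B'}B$ and $Y$ are stably
birational.
\end{proposition}

\begin{proof}
Identify $\Delta$ with $\Delta'$ by $f$. Let $\ell_b(x)$ and $\ell'_b(x')$ be linear forms vanishing at
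$b$ on $B$ and $B'$. Write $f$ as a pair of binary forms. Then
$\ell'_b(f(x))=\ell_b(x)q_b(x)^2$ for some forms $q_b$.

Put $w_1=w$ and $w_2=P/w$, in the notation of Lemma \ref{IV}. Then $X$ and $Y$ are birational to the
hypersurfaces $w_1w_2=\prod\ell_b(x)$ and $w'_1w'_2=\prod\ell'_b(x')$ in $\PP(1,1,2,2)$. We choose the
coordinates so that the map $X\dashrightarrow Y$ is
\[
x'=f(x),\qquad w'_i=w_i\prod q_b(x).
\]
By \eqref{eps}, the elements of $G$ act linearly on $x$ and $x'$, and monomially on the $w_i$ and the
$w'_i$. Their lifts to the affine cone $\hat X$ form an extension $\hat G$ of $G$ by $\Gm$. This group
acts on the cone $\hat Y$ so that the displayed map is equivariant, and it permutes the forms $q_b$
up to scalars.

Introduce variables $u_b$ and $v_b$, $b\in\Delta$. Let $\hat G$ act on each of these two sets as it acts
on the $q_b$, exchanging the sets when $\chi=-1$. Let $\hat Z\subset\hat X\times\hat Y\times\Gm^8$ be
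given by $w_1w_2\ne0$ and
\[
\ell'_b(x')=u_bv_b\,\ell_b(x),\qquad w'_1=w_1\prod u_b,\qquad w'_2=w_2\prod v_b.
\]
An element of $\hat G$ takes each equation to another one, up to a constant factor on one side. That
factor is $1$, because all the equations hold on the invariant subvariety given by the graph of
$\hat X\to\hat Y$ and $u_b=v_b=q_b(x)$. So $\hat Z$ is invariant.

A second copy of $\Gm$ acts on $\hat Z$: an element $\beta$ multiplies $u$ and $v$ by $\beta$, acts on
$\hat Y$ as the scalar $\beta^2$, and acts trivially on $\hat X$. Let $Z=\hat Z/\Gm^2$. It is a
$G$-variety with equivariant rational maps to $X$ and $Y$. The subvariety $u_b=v_b=q_b(x)$ has degree
$1$ over $X$ and odd degree $\deg f$ over $Y$.

A general fiber of either map is a dense open subset of
\[
W=\{(u:v)\in\PP^7\mid(u_bv_b)_{b\in\Delta}\in\Pi\},
\]
where $\Pi$ is a two-dimensional subspace on which any two coordinates are independent. Over $X$, the
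subspace $\Pi$ consists of the vectors $(\ell'_b(x')/\ell_b(x))_b$ with $x'$ varying. Over $Y$, we
replace $u_b$ and $v_b$ by their inverses and exchange the roles of $x$ and $x'$. The variety $W$ is
irreducible of dimension $5$. It is cut out by two bilinear forms $h_1(u,v)$ and $h_2(u,v)$,
corresponding to a basis of $\Pi^\perp$.

Now twist as in \ref{twist}, and let $L$ be the function field of $X_K$ or $Y_K$. The generic fiber of
$Z_K$ over $L$ is birational to a form of $W$ lying in a Severi--Brauer variety of dimension $7$. It has
a point of odd degree. So the Severi--Brauer variety is $\PP^7_L$, and our form is an intersection of
two quadrics over $L$. Two quadratic forms have a common zero if and only if their generic linear
combination is isotropic \cite{Br}. By Springer's theorem on extensions of odd degree, our form has an
$L$-point $(u^0:v^0)$.

A reflection, viewed as a Galois automorphism, exchanges $u_b$ and $v_b$ up to scalars. So $u^0$ and
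$v^0$ have the same support. This support has at least two elements, since $\Pi$ contains no
coordinate axis. No non-zero vector of $\Pi^\perp$ has two zero coordinates. Hence the linear forms
$h_1(u^0,\cdot)$ and $h_2(u^0,\cdot)$ are independent, and so are $h_1(\cdot,v^0)$ and $h_2(\cdot,v^0)$.

The line through $(u^0:0)$ and $(0:v^0)$ is defined over $L$. A point $(u+\alpha u^0:v+\beta v^0)$ lies on
$W$ if and only if
\[
h_i(u,v)+\alpha\,h_i(u^0,v)+\beta\,h_i(u,v^0)=0,\qquad i=1,2.
\]
For general $(u,v)$ this system has exactly one solution. So projection from the line is a birational
map onto $\PP^5_L$.

Thus $Z_K$ is birational to both $X_K\times\PP^5$ and $Y_K\times\PP^5$. We conclude by \ref{twist}.
\end{proof}

\begin{say}{\it Proof of Theorem \ref{main}.}
By Proposition \ref{curves}, a subgroup stably conjugate to one in (H) contains an involution that fixes
a curve of genus $\ge2$. A subgroup stably conjugate to one in (E) contains an involution that fixes an
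elliptic curve. In (E) all fixed curves have genus $\le1$. In (B) and (C) they are rational, and the same
holds in (A) by \cite[\S\S2--3]{P}. This separates (H) and (E) from each other and from the remaining
series. Proposition \ref{Cnec} separates (C) from (A) and (B).

Part (1) is Proposition \ref{propA}. Part (2) follows from \ref{seriesB} and Theorem \ref{rigid}. Part (3)
follows from Propositions \ref{Cnec} and \ref{Csuf}, and part (4) from Propositions \ref{Enec}
and \ref{Esuf}. \qed
\end{say}

\end{document}
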